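\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\inte}{int}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{defi}{Definition}

\title[Smoothing negatively curved polyhedral manifolds]{On the bi-Lipschitz smoothing of negatively curved polyhedral manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every piecewise hyperbolic CAT($-1$) PL manifold of bounded geometry is bi-Lipschitz homeomorphic to a Hadamard manifold of pinched negative curvature. We deduce that its boundary at infinity is bi-H\"older equivalent to the round sphere.
\end{abstract}

\maketitle

\section{Introduction}
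Since Gromov's essay \cite{Gr}, the gluing of hyperbolic polyhedra has been a major source of negatively curved manifolds. Reflection groups \cite{Mo}, branched covers \cite{GT} and strict hyperbolization \cite{CD} all give metrics of this kind. They are locally CAT($-1$), but singular in codimension two, and a problem going back to Gromov is to decide how far such metrics are from Riemannian ones. For closed manifolds there is a real gap. A closed locally CAT($-1$) PL manifold need not have the homotopy type of a closed smooth manifold \cite[\S 2.1]{DJL}, and further obstructions are known in nonpositive curvature \cite{DJL,Sta}.

\bigskip

In this paper we consider the smoothing problem on the universal cover: can the metric be made Riemannian and negatively curved by a bi-Lipschitz change? One obstruction is known. There are piecewise hyperbolic CAT($-1$) topological manifolds whose boundary at infinity is not a sphere (see \cite{DJ} and \cite[\S 2.4]{DJL}). Their triangulations are not PL, and we show that in the PL case there is no obstruction.

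A {\em piecewise hyperbolic complex} is a simplicial complex made of geodesic simplices of hyperbolic space, with the induced length metric. It has {\em bounded geometry} if its simplices have finitely many isometry types and the number of simplices at a vertex is bounded.

\begin{theo}\label{TH1}
Let $X$ be a piecewise hyperbolic CAT$(-1)$ complex of bounded geometry which is a PL manifold of dimension $n\ge 2$, without boundary. Then $X$ is bi-Lipschitz homeomorphic to $\R^n$ equipped with a complete smooth Riemannian metric whose sectional curvatures lie between two negative constants.
\end{theo}

Stone \cite{Sto} proved that such an $X$ is homeomorphic to $\R^n$, and Davis and Januszkiewicz \cite{DJ} that its boundary is a sphere. These results give no control on the metric. The closest metric results are the smoothings of Gromov and Thurston \cite{GT} and of Ontaneda \cite{On}. They are equivariant, but they apply to particular complexes, whose singular strata have wide normal neighbourhoods. As far as we know, Theorem \ref{TH1} was open for every $n\ge 4$, even up to quasi-isometry, and already for the four-dimensional Davis complexes of \cite{PS}.

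We do not smooth the singularities where they are. We describe $X$ by a sequence of polyhedral spheres, each mapped to the previous one by a contraction, and we build a new metric from this sequence (Theorem \ref{TH2}). The contractions have to be turned into diffeomorphisms, which increases their derivatives by a large factor near a set of codimension one. The point is that, after a generic perturbation, a long orbit comes near this set at most $n-1$ times.

\bigskip

The theorem applies to the strict hyperbolization of any closed PL manifold, smoothable or not, and to every hyperbolic Coxeter group whose nerve is a PL sphere. For groups it gives:

\begin{cor}\label{cor:groups}
Let $X$ be as in Theorem \ref{TH1}. Its boundary at infinity, with any visual metric, is bi-H\"older homeomorphic to the round sphere $S^{n-1}$. A group acting properly and cocompactly by isometries on $X$ acts properly and cocompactly, by uniformly bi-Lipschitz homeomorphisms, on a Hadamard $n$-manifold of pinched negative curvature.
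\end{cor}

By the non-smoothable examples quoted above, this action cannot always be made isometric.

\bigskip

The paper is organized as follows. Section 2 collects the tools from PL topology, in a form suited to uniform estimates. Section 3 constructs a pinched metric from a sequence of contractions. In Section 4 we find such a sequence in $X$, and we prove Theorem \ref{TH1} and Corollary \ref{cor:groups}.

\section{Polyhedra of finite type}
We refer to \cite{RS} for PL topology and to \cite{BH} for CAT($\kappa$) spaces.

\subsection{Finite type}
A simplicial complex is {\em bounded} if the number of simplices at a vertex is bounded. Unless otherwise stated, each component carries the length metric for which the simplices are regular with unit edges. We regard a family of complexes as a single complex, their disjoint union. Thus all bounds below are uniform in the family.

\begin{defi}
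Let $K$ and $L$ be bounded complexes. An object on $|K|$ (a subpolyhedron, a subdivision, a smooth structure, a metric) is {\em of finite type} if its restrictions to the open stars of the vertices fall into finitely many classes under simplicial isomorphisms. A map $|K|\to|L|$ is {\em of finite type} if images and preimages of stars meet a bounded number of simplices, and if its restrictions to the stars fall into finitely many classes under simplicial isomorphisms of source and target.
\end{defi}

Finitely many objects of finite type have only finitely many joint configurations on balls of any fixed radius. Suppose that a construction has a bounded number of steps, and that each step makes a choice near each simplex using only data of finite type in a bounded neighbourhood. We always make the same choice in isomorphic situations, so that the result is of finite type. This applies to the usual construction of subdivisions which make a subpolyhedron a subcomplex, or a PL map simplicial.

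Let $K^{[m]}$ be the edgewise subdivision of $K$, for some ordering of the vertices. Its vertices are the points with barycentric coordinates in $\frac1m\Z$. These complexes are bounded uniformly in $m$, and the metric of $K^{[m]}$ is uniformly comparable to $m$ times that of $K$. A family of objects indexed by $m$, and possibly by other parameters, is {\em of finite type at scale $1/m$} if it is of finite type on the disjoint union of the corresponding copies of $K^{[m]}$.

\begin{lm}\label{lm:rational}
Let $\Phi(\cdot,t):|K|\to|L|$ be uniformly bi-Lipschitz homeomorphisms, where $t$ ranges over a cube. Assume that on each simplex, in barycentric coordinates, $\Phi$ is one of finitely many PL functions of $(x,t)$, whose pieces and values are given by affine forms with rational coefficients. Then the maps $\Phi(\cdot,t)$, for $t$ with coordinates in $\frac1m\Z$, are of finite type at scale $1/m$.
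\end{lm}

\begin{proof}
Since barycentric coordinates sum to $1$, we may take the forms to be linear in $(x,t)$. Let $Q$ be a common denominator of their coefficients. Near a vertex $x_0$ of $K^{[m]}$ write $mx=mx_0+\xi$ with $\xi$ bounded. For each form $\ell$ we have $m\ell(x,t)=\ell(mx_0,mt)+\ell(\xi,0)$, and the first term lies in $\frac1Q\Z$. A form which delimits a piece therefore has constant sign near $x_0$, or is one of finitely many functions of $\xi$. A form which gives a coordinate of $m\Phi$ is one of finitely many functions of $\xi$, up to adding an integer.
\end{proof}

\subsection{Tame homeomorphisms and dual cells}
Let $K$ be a bounded triangulation of a PL manifold without boundary. A self-homeomorphism $\psi$ of $|K|$ is {\em tame} if some bi-Lipschitz self-homeomorphism of $|K|\times[0,1]$ is the identity on the bottom and $\psi$ on the top. Tame homeomorphisms form a group, which is invariant under bi-Lipschitz conjugation. The radial extension of a bi-Lipschitz homeomorphism of the boundary of a ball is bi-Lipschitz. Hence a bi-Lipschitz homeomorphism is tame in each of the following cases, where $K'$ is a subdivision of finite type:
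\begin{itemize}
\item it preserves every simplex of $K'$;
\item it is supported in a union of disjoint open vertex stars of $K'$, and preserves each of them.
\end{itemize}

Let $L$ triangulate a closed PL manifold. The {\em dual cell} $D(\tau)$ of a simplex $\tau$ is the set of points whose largest barycentric coordinate is attained at every vertex of $\tau$. It is a PL ball, whose boundary is the union of the $D(\sigma)$ with $\sigma\supsetneq\tau$. We need the following result of Cohen.

\begin{prop}[{\cite[\S 5]{Co}}]\label{prop:cohen}
Let $s$ be a simplicial map from a compact PL manifold $M$ to $L$, and let $D=D(\tau)$. Then $s^{-1}(D)$ is empty or a PL manifold of dimension $\dim M-\dim\tau$, with boundary $s^{-1}(\partial D)\cup(s^{-1}(D)\cap\partial M)$.
\end{prop}

Suppose that $M$ is closed and has the dimension of $L$. Following \cite{Co}, we call $s$ {\em transversely cellular} if every $s^{-1}(D)$ is a PL ball. A homeomorphism $h:M\to|L|$ {\em follows} $s$ if $h^{-1}(D)=s^{-1}(D)$ for all dual cells $D$. By coning, in order of increasing dimension, a transversely cellular map of finite type is followed by a PL homeomorphism of finite type.

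\subsection{Smoothings}
A {\em smoothing} of a PL manifold $M$ without boundary is a smooth structure for which some PL triangulation is a smooth triangulation. Two smoothings are {\em concordant rel $C$} if they are the ends of a smoothing of $M\times[0,1]$ which is a product near $C\times[0,1]$. Here and below, $A,C,C_i,D$ are closed subpolyhedra.

We use the classical smoothing theory, which holds in all dimensions (\cite{HM}; see also \cite[Essays I and IV]{KS}). A smoothing determines a section of a bundle over $M$ with fibre $PL/O$. Concordance classes rel $C$ of smoothings with a given germ along $C$ correspond bijectively to homotopy classes rel $C$ of sections extending the given one. The space $PL/O$ is simply connected, and its homotopy groups are finite by \cite{KM}. This gives the first four of the following facts. The fifth is a form of the theorem that concordance implies isotopy.
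\begin{itemize}
\item[(S1)] If $C\subset D$ and $D\setminus C$ is relatively compact, the germs of smoothings along $D$ with a given germ along $C$ form finitely many concordance classes rel $C$.
\item[(S2)] A concordance of germs along $D$ which starts at the germ of a smoothing $\alpha$ extends to a concordance starting at $\alpha$.
\item[(S3)] If $\alpha$ and $\beta$ are concordant rel $C_1\cap C_2$, some smoothing is concordant to $\alpha$ rel $C_1$ and to $\beta$ rel $C_2$. (Cut off the homotopy of sections.)
\item[(S4)] If the components of $A$ are PL balls, any two germs along $A$ are concordant, and concordant smoothings which agree near $A$ are concordant rel $A$.
\item[(S5)] If $\alpha$ and $\beta$ are concordant rel $C$, there is a diffeomorphism from $(M,\alpha)$ to $(M,\beta)$ which is the identity near $C$.
\end{itemize}

The next lemma is a uniform version of this theory, in the spirit of \cite{At}.

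\begin{lm}\label{lm:smoothing}
Let $M$ have a bounded triangulation $K$, and let $A$ be of finite type.
\begin{enumerate}
\item A smoothing whose germ along $A$ is of finite type is concordant rel $A$ to a smoothing of finite type.
\item If $\alpha$ and $\beta$ are of finite type and concordant rel $A$, there is a diffeomorphism $\psi:(M,\alpha)\to(M,\beta)$ of finite type which is tame, moves points by a bounded distance, and is the identity near $A$.
\end{enumerate}
\end{lm}

A smoothing of finite type carries a Riemannian metric of finite type, built with a partition of unity. By compactness in each of the finitely many local situations, this metric has bounded curvature and is bi-Lipschitz to the metric of $K$. For the same reason a diffeomorphism of finite type is bi-Lipschitz, with bounded covariant derivatives of each order.

\begin{proof}
We may assume that $A$ is a subcomplex. Let $B_j$ be the union of $A$ and the simplices of dimension less than $j$.

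(1) Suppose that the germ along $B_j$ is of finite type. For a $j$-simplex $\sigma\not\subset A$, there are finitely many possible germs along $\partial\sigma$. By (S1), each has finitely many classes of extensions along $\sigma$, and we choose a representative of each class. By (S2), a concordance rel $B_j$ makes the germ along every such $\sigma$ equal to a representative. The germ along $B_{j+1}$ is now of finite type, and we conclude by induction.

(2) Put $\alpha_0=\alpha$, and suppose that $\alpha_j$ is of finite type and concordant to $\beta$ rel $B_j$. For a $j$-simplex $\sigma\not\subset A$, let $V_\sigma$ be the open star of its barycentre in the barycentric subdivision. These sets are disjoint. If $C_1$ is the complement of their union, then $C_1\cap B_{j+1}=B_j$. By (S3), there is a smoothing $\alpha_{j+1}$ concordant to $\alpha_j$ rel $C_1$ and to $\beta$ rel $B_{j+1}$. Its germ along $C_1\cup B_{j+1}$ is of finite type. By (1) we may assume that $\alpha_{j+1}$ itself is of finite type.

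By (S5), there is a diffeomorphism $(V_\sigma,\alpha_j)\to(V_\sigma,\alpha_{j+1})$ with compact support, and we choose it according to the local situation. Together, these give a tame diffeomorphism $(M,\alpha_j)\to(M,\alpha_{j+1})$ of finite type. After $\dim M+1$ steps we reach $\beta$.
\end{proof}

\section{A pinched metric built from a sequence of contractions}
Fix integers $d\ge1$ and $\Lambda$. A {\em tower} is a sequence $N_0,N_1,\dots$ of triangulated PL $d$-spheres, with at most $\Lambda$ simplices at each vertex, and of uniformly Lipschitz maps $f_k:N_{k+1}\to N_k$. We write $N$ for the union of the $N_k$, $K$ for its triangulation, and $f$ for the union of the maps. The tower is {\em contracting} if there are $C$ and $\mu<1$ such that
$$\Lip(f_k\circ\dots\circ f_{k+l-1})\le C\mu^l\qquad\text{for all }k,l.$$

Suppose that the $f_k$ are uniformly bi-Lipschitz homeomorphisms. The {\em telescope} of the tower is the length space obtained from the cylinders $N_k\times[0,1]$ by gluing $(x,0)\in N_{k+1}\times[0,1]$ to $(f_k(x),1)$, and by attaching a cone to $N_0\times\{0\}$. Its bi-Lipschitz class does not change if we compose $f$ on either side with a tame homeomorphism. Nor does it change if we {\em group the levels}, that is, keep every $l$-th sphere and compose the maps in between.

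\begin{theo}\label{TH2}
There is $\lambda=\lambda(d,\Lambda)>0$ with the following property. Consider a tower of $\lambda$-Lipschitz maps $f_k=s_k\circ\pi_k$, where
\begin{itemize}
\item $s_k$ is a transversely cellular simplicial map from a subdivision $K'_k$ of $N_{k+1}$ to a subdivision $L_k$ of $N_k$;
\item $\pi_k$ is a homeomorphism which maps each closed simplex of $K'_k$ diffeomorphically onto itself;
\item these subdivisions and maps are of finite type.
\end{itemize}
Then there are PL homeomorphisms $h_k$ of finite type, following $s_k$, such that the telescope of $(h_k\circ\pi_k)$ is bi-Lipschitz to $\R^{d+1}$ with a complete smooth metric of pinched negative curvature.
\end{theo}

We replace the maps first by PL homeomorphisms, then by diffeomorphisms. Each replacement spoils the Lipschitz constant near a thin set, and each time we recover a contracting tower by general position. The metric is then given by an explicit formula.

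\subsection{General position}
For each vertex $v$ of $K$ choose a PL embedding $c_v$ of its closed star in $\R^d$, with rational data and depending only on the isomorphism class of the star. Let $x_v$ be the barycentric coordinate of $v$, and put $\chi_v(x)=\max\big(0,x_v-\frac1{4(d+1)}\big)$. For $1\le i\le d$ and $t\ge0$ consider the move
$$x\longmapsto c_v^{-1}\big(c_v(x)+\kappa\min(t,\chi_v(x))\,e_i\big).$$
For a small rational $\kappa=\kappa(d,\Lambda)>0$, these moves are uniformly bi-Lipschitz PL homeomorphisms supported in the open star of $v$.

Colour the vertices with $r=\Lambda+1$ colours, so that adjacent vertices have different colours. For $t=(t_{c,i})$ in a cube $I=[0,t_*]^{rd}$, define $\varphi_t:N\to N$ as follows. Take the colours $c$ in turn, and at every vertex of colour $c$ make the $d$ moves with parameters $t_{c,1},\dots,t_{c,d}$. The maps $\varphi_t$ are tame, PL isotopic to the identity, and $C_0$-Lipschitz with $C_0=C_0(d,\Lambda)\ge1$. We set $\lambda=1/(8C_0)$.

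If $t_*$ is small, then for every $x\in N$ and every subpolyhedron $\Sigma$ of dimension less than $d$,
\begin{equation}\label{eq:null}
\{t\in I:\ \varphi_t(x)\in\Sigma\}\quad\text{has measure zero.}
\end{equation}
Indeed, choose $v$ with $x_v\ge1/(d+1)$. At all the successive positions of $x$ we have $\chi_v\ge t_*$. So the moves at $v$ act on this point as the translation by $\kappa(t_{c,1},\dots,t_{c,d})$ in the chart $c_v$. The other moves are bi-Lipschitz and do not involve these $d$ parameters. Fubini's theorem gives (\ref{eq:null}).

The orbit count in the next proof is of the kind used to obtain small boundaries in topological dynamics \cite{Li}.

\begin{lm}\label{lm:gp}
Let $f$ be a tower of PL maps of finite type, and $\Sigma\subset N$ a subpolyhedron of finite type with $\dim\Sigma<d$. Suppose that maps $f^m_k:N_{k+1}\to N_k$ and $\varphi^m_t:N_k\to N_k$, and constants $C_1,C_2\ge1$, satisfy:
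\begin{enumerate}
\item $f^m\to f$ and, for each $t$, $\varphi^m_t\to\varphi_t$, uniformly on $N$ as $m\to\infty$;
\item all $\varphi_t^m$ are $C_1$-Lipschitz and all $f^m$ are $C_2$-Lipschitz;
\item for each $\delta>0$ and all large $m$, the map $f^m$ is locally $\frac1{2C_1}$-Lipschitz outside the closed $\delta$-neighbourhood of $\Sigma$.
\end{enumerate}
Then there are $m$ and a periodic sequence $(t_k)$ in $I$ such that the tower $(\varphi^m_{t_k}\circ f^m_k)$ is contracting.
\end{lm}

\begin{proof}
Fix $l>d$ with $(C_1C_2)^d2^{d-l}\le1/2$. A {\em block} is a set of levels $\{jl+1,\dots,(j+1)l\}$. We look for an $l$-periodic sequence $(t_k)$ such that, with $F_k=\varphi_{t_k}\circ f_k$, every orbit $x_k=F_k(x_{k+1})$ through a block has at most $d$ terms in $\Sigma$.

Let $A^i_k\subset N_k$ be the set of last terms of those orbits, from the top of the block down to level $k$, which have at least $i$ terms in $\Sigma$. It is a compact polyhedron. We arrange that $\dim A^i_k\le d-i$, by descending induction on $k$ in all blocks at once. This holds at the top level, and for $i\ge1$
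$$A^i_k=F_k(A^i_{k+1})\cup\big(F_k(A^{i-1}_{k+1})\cap\Sigma\big).$$
For $i\le d+1$, the polyhedron $f_k(A^{i-1}_{k+1})$ has finite $(d-i+1)$-dimensional measure. By (\ref{eq:null}) and Fubini's theorem, for almost every $t$ its intersection with $\varphi_t^{-1}(\Sigma)$ has measure zero. This intersection is a polyhedron, so its dimension is at most $d-i$. There are countably many blocks, so one value of $t$ works for all of them. In the end all the sets $A_k^{d+1}$ are empty, as required.

There is now $\delta>0$ such that every sequence through a block with $\dist(x_k,F_k(x_{k+1}))\le\delta$ has at most $d$ terms within $\delta$ of $\Sigma$. For sequences starting in a given closed simplex, this follows from compactness. Since $F$ and $\Sigma$ are of finite type, only finitely many situations occur.

For large $m$, the orbits of $(\varphi^m_{t_k}\circ f^m_k)$ are such sequences. The composition of the $l$ maps defined on a block is then locally, hence globally, Lipschitz with constant $(C_1C_2)^d2^{d-l}\le1/2$.
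\end{proof}

\subsection{From cellular maps to homeomorphisms}
\begin{prop}\label{prop:homeo}
Under the hypotheses of Theorem \ref{TH2}, there are PL homeomorphisms $h_k$ of finite type following $s_k$, and a contracting tower of PL homeomorphisms of finite type whose telescope is bi-Lipschitz to that of $(h_k\circ\pi_k)$.
\end{prop}

\begin{proof}
We omit the index $k$. The linear interpolants of $\pi$ on fine edgewise subdivisions of $K'$ converge to $\pi$ in Lipschitz norm on each simplex. They are eventually homeomorphisms preserving each simplex, so they differ from $\pi$ by tame homeomorphisms. We may therefore assume instead that $\pi$ is a PL homeomorphism of finite type and that $f=s\circ\pi$ is $2\lambda$-Lipschitz.

Fix $\eta\in(0,1/2]$. Every $x\in|L|$ can be written in a unique way as
\begin{equation}\label{eq:handle}
x=\frac{y+\eta z}{1+\eta},\qquad y\in\inte\tau,\quad z\in D(\tau),\quad\tau\in L.
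\end{equation}
Namely, $y_v=\max(0,(1+\eta)x_v-\theta)$, where $\theta>0$ is determined by $\sum y_v=1$. Put $q(x)=y$. The map $q$ is PL and preserves each simplex, and $q^{-1}(D)=D$ for each dual cell $D$. In barycentric coordinates it is the nearest point projection of $(1+\eta)x$ to the simplex. So it is Lipschitz uniformly in $\eta$, and it moves points by $O(\eta)$. On the part of a simplex $\tau$, of any dimension, where all the coordinates of $\tau$ exceed $\eta$, it is a homothety of ratio $1+\eta$.

We claim that there is a PL homeomorphism $h':|K'|\to|L|$ of finite type such that
\begin{equation}\label{eq:qh}
q\circ h'=q\circ s.
\end{equation}
Consider the polyhedron $E=\bigcup_\tau\tau\times s^{-1}(D(\tau))\subset|L|\times|K'|$. Consider also the triples $(\sigma,\tau,\delta)$, where $\tau\in L$, where $\delta$ is a simplex of the barycentric subdivision lying in $D(\tau)$, and where $\sigma\in K'$ is mapped by $s$ onto the smallest simplex of $L$ containing $\delta$. Through (\ref{eq:handle}), regard $\tau\times\delta$ as a convex cell of $|L|$. The cells
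$$\sigma\cap s^{-1}(\tau\times\delta)\qquad\text{and}\qquad\tau\times(\sigma\cap s^{-1}(\delta))$$
form convex cell complexes on $|K'|$ and on $E$. In both, the face relation is inclusion of the three entries of the triple. The map $q\circ s$ on the first cell, and the first projection on the second, are affine maps onto $\tau$.

Choose in each open cell a point lying over the barycentre of $\tau$. The resulting derived subdivisions are isomorphic. This gives a PL homeomorphism $|K'|\to E$ which carries $q\circ s$ to the first projection. Now let $h''$ be a PL homeomorphism of finite type following $s$. Then $(y,x)\mapsto(y+\eta h''(x))/(1+\eta)$ is a PL homeomorphism $E\to|L|$ which carries the first projection to $q$. The claim follows.

For $0<\varepsilon<1$ the map $q_\varepsilon=(1-\varepsilon)q+\varepsilon\,\mathrm{id}$ is a PL homeomorphism, since it only replaces $\eta$ by a smaller positive number in (\ref{eq:handle}). It preserves the dual cells. By (\ref{eq:qh}), $h=q_\varepsilon\circ h'$ follows $s$, and
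$$h\circ\pi=(1-\varepsilon)\,q\circ f+\varepsilon\,h'\circ\pi .$$
This convex combination is taken inside simplices of $L$. Choose $\varepsilon$, depending on $\eta$, so that $\varepsilon\Lip(h'\circ\pi)\le\lambda$.

As $\eta\to0$, the maps $h\circ\pi$ are uniformly Lipschitz and converge uniformly to $f$. Suppose that $\pi(x)$ lies in a $d$-simplex of $K'$ and that all its coordinates there exceed $\eta$. Near $x$, the Lipschitz constant of $h\circ\pi$ is then at most $2\lambda(1+\eta)+\lambda\le1/(2C_0)$. We apply Lemma \ref{lm:gp} with $\eta=1/m$, $\varphi^m_t=\varphi_t$, $C_1=C_0$, and with $\Sigma$ the preimage under $\pi$ of the $(d-1)$-skeleton of $K'$. It gives a contracting tower $(\varphi_{t_k}\circ h_k\circ\pi_k)$. Since the $\varphi_t$ are tame, this tower has the required telescope.
\end{proof}

\subsection{From homeomorphisms to diffeomorphisms}
\begin{prop}\label{prop:diffeo}
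Consider a contracting tower of PL homeomorphisms of finite type. Its telescope is bi-Lipschitz to that of a contracting tower of diffeomorphisms of finite type, for a smoothing of finite type in which $N_0$ is the standard sphere.
\end{prop}

\begin{proof}
After grouping the levels, $f$ is $\frac14$-Lipschitz. It is a simplicial isomorphism between subdivisions of finite type. Move the vertices of these subdivisions slightly, within their open simplices of $K$, to rational points. This composes $f$ with tame homeomorphisms. So we may assume that $f$ is rational and $\frac12$-Lipschitz.

Pull back the standard smoothing of $N_0$ to all the $N_k$ by the maps of the tower. For large $m$, let $A_m$ be the union of the parts of the $d$-simplices of $K$ where all $d+1$ coordinates are at least $1/m$. By (S4), (S2) and Lemma \ref{lm:smoothing}(1), our smoothing is concordant to smoothings $\alpha_m$ which are of finite type at scale $1/m$ and which agree with the affine structure near $A_m$. In particular $f^*\alpha_m$ is concordant to $\alpha_m$.

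We first smooth the perturbations. For $t\in I$, let $t'$ be obtained by rounding each coordinate down to a multiple of $1/m$. The smoothings $\varphi_{t'}^*\alpha_m$ are concordant to $\alpha_m$. By Lemma \ref{lm:rational}, they are of finite type at scale $1/m$, jointly in $m$ and $t'$. Apply Lemma \ref{lm:smoothing}(2), with $A=\emptyset$, on the disjoint union over all $(m,t')$. We get diffeomorphisms $\varphi^m_t=\varphi_{t'}\circ\psi_{m,t'}$ of $(N,\alpha_m)$ which are $O(1/m)$-close to $\varphi_t$. Lipschitz constants are invariant under rescaling, so these maps are $C_1$-Lipschitz for the metric of $K$, with $C_1$ independent of $m$ and $t$.

Group the levels again so that $f$ is $\frac1{2C_1}$-Lipschitz, keeping $\alpha_m$ and $\varphi^m_t$ on the remaining levels. Let $K''$ be a rational subdivision of finite type such that $f$ maps each of its simplices affinely into a simplex of $K$. Let $\Sigma$ be its $(d-1)$-skeleton. Let $A'_m$ be the union of the parts of the $d$-simplices of $K''$ where all coordinates are at least $R/m$. For a fixed large integer $R$, both $A'_m$ and $f(A'_m)$ lie in $A_m$. So $\alpha_m$ and $f^*\alpha_m$ agree near $A'_m$, and by (S4) they are concordant rel $A'_m$.

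By Lemma \ref{lm:rational} and its proof, $f^*\alpha_m$ and $A'_m$ are of finite type at scale $1/m$. Lemma \ref{lm:smoothing}(2) now gives $\alpha_m$-diffeomorphisms $f^m=f\circ\psi_m$ which are uniformly Lipschitz, $O(1/m)$-close to $f$, and equal to $f$ on $A'_m$. Lemma \ref{lm:gp} provides a contracting tower $(\varphi^m_{t_k}\circ f^m_k)$ for some fixed $m$. It is of finite type, and it differs from $f$ by tame homeomorphisms. Finally, $(N_0,\alpha_m)$ is the standard sphere by (S5).
\end{proof}

\subsection{The metric}
Together with Propositions \ref{prop:homeo} and \ref{prop:diffeo}, the next statement proves Theorem \ref{TH2}. As in the warping trick of Farrell and Jones \cite{FJ}, we start from a large hyperbolic ball, so that the intrinsic curvature of the spheres is negligible.

\begin{prop}\label{prop:metric}
The telescope of the tower given by Proposition \ref{prop:diffeo} is bi-Lipschitz to $\R^{d+1}$ with a complete smooth metric of pinched negative curvature.
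\end{prop}

\begin{proof}
Choose a Riemannian metric of finite type on $N$ which is the unit round metric on $N_0$. Identify all the $N_k$ with $S^d=N_0$ by the maps of the tower. We get metrics $g_k$ on $S^d$, of uniformly bounded curvature, with $g_{k+1}\le Cg_k$.

Let $\Phi$ be a composition of $l$ consecutive maps of the tower. By the chain rule, $\nabla d\Phi$ and $\nabla^2d\Phi$ are sums of $O(l^2)$ terms. Each term is $O(\mu^l)$, because the single maps have bounded derivatives and the tower is contracting. Hence, for a fixed $\nu\in(\mu,1)$,
\begin{equation}\label{eq:decay}
\|g_j\|_{C^2(g_k)}\le C\nu^{2(k-j)}\qquad(j\le k).
\end{equation}

Choose $c>0$ with $e^c\nu<1$. Let $w$ be the convolution of $\sinh(c\max(t,0))$ with a smooth function which is positive on $(0,1)$ and zero elsewhere. For $R\ge1$ put
$$w_0(t)=c^{-1}e^{-cR}\sinh(c(R+t)),\qquad w_j(t)=w(t-j+1)\quad(j\ge1).$$
For $t>-R$ these functions satisfy $w_j\ge0$, $w_j'\ge cw_j$ and $w_j''\ge c^2w_j$. On $\R^{d+1}$, in polar coordinates with radius $R+t$, define
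$$G=dt^2+e^{2cR}H_t,\qquad H_t=\sum_{j\ge0}w_j(t)^2g_j .$$
The sum is locally finite. For $t\le0$ the metric $G$ has constant curvature $-c^2$. So $G$ is smooth and complete.

Let $t\in[k,k+1]$ with $k\ge0$. Only the terms $j\le k+1$ are present, and $w_k(t)$ is bounded below. The functions $w_j$, $w_j'$, $w_j''$ are $O(e^{c(k-j)})$. By (\ref{eq:decay}), $H_t$ is comparable to $g_{k+1}$, and $H_t$, $H_t'$, $H_t''$ are bounded in $C^2(g_{k+1})$. These bounds do not depend on $k$ or $R$. For each fixed $R$, it follows that $(\R^{d+1},G)$ is bi-Lipschitz to the telescope.

The shape operator of the level spheres is $S=\frac12H^{-1}H'$. It satisfies $c\le S\le C$. The radial curvature operator is $-(S'+S^2)$, which is bounded, and
$$H((S'+S^2)Y,Y)=\tfrac12H''(Y,Y)-H(SY,SY).$$
Since $H(SY,Z)=\sum w_jw_j'g_j(Y,Z)$, the Cauchy--Schwarz inequality gives $H(SY,SY)\le\sum(w_j')^2g_j(Y,Y)$. Therefore
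$$H((S'+S^2)Y,Y)\ge\sum w_jw_j''g_j(Y,Y)\ge c^2H(Y,Y).$$
So the planes containing $\partial_t$ have curvature in $[-C,-c^2]$.

By the Gauss equation, the planes tangent to the spheres have curvature in $[-C,-c^2+Ce^{-2cR}]$. By the Codazzi equation, the components of the curvature tensor on three unit tangential vectors and $\partial_t$ are $O(e^{-cR})$. Any other plane has an orthonormal basis $Y$, $\cos\vartheta\,Z+\sin\vartheta\,\partial_t$, with $Y,Z$ tangential and orthonormal. Its curvature is thus a convex combination of the two previous kinds, up to $O(e^{-cR})$. For large $R$, all sectional curvatures lie in $[-C,-c^2/2]$.
\end{proof}

\section{Piecewise hyperbolic manifolds}
Let $X$ be as in Theorem \ref{TH1}, and fix a point $o$ in the interior of an $n$-simplex. The spheres centred at $o$ are related by contractions, but these are not polyhedral. We replace the distance to $o$ by a polyhedral convex function and use its gradient flow.

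In the hyperboloid model, each simplex of $X$ spans a simplicial cone in Minkowski space. These cones glue to a complex $\hat X$, in which $X$ is the set $\langle x,x\rangle=-1$. A function on a geodesic simplex is {\em linear} if it is the restriction of a linear form. A continuous function is {\em polyhedral} if it is linear on the simplices of a geodesic subdivision.

An inequality such as $F''\ge F$ is meant along every unit speed geodesic, in the sense of distributions. It is preserved by finite maxima. By the CAT($-1$) inequality it holds for $\cosh\dist(o,\cdot)$. Hence
$$F=\cosh^2\dist(o,\cdot)\qquad\text{satisfies}\qquad F''\ge2F.$$

\subsection{A polyhedral convex function}
We glue local functions by taking maxima, as in Richberg's method \cite{Ri}. Here ``homogeneous'' means positively homogeneous of degree one.

\begin{lm}\label{lm:cone}
Let $Y$ be the Euclidean cone over a finite piecewise spherical CAT$(1)$ complex. Let $\psi:Y\to\R$ be convex, Lipschitz and homogeneous. For each $\varepsilon>0$ there is a convex homogeneous PL function $\tilde\psi$ with $\psi\le\tilde\psi\le\psi+3\varepsilon|\cdot|$.
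\end{lm}

\begin{proof}
We use induction on $\dim Y$. In dimension at most one, $\psi$ is already PL. Put $\psi_1=\psi+\varepsilon|\cdot|$, and let $p$ be a unit vector. For small $\vartheta$, the vectors at angle at most $\vartheta$ from $p$ form a conical neighbourhood $U_p$ of $(1,0)$ in a product $\R\times Y_p$, where $Y_p$ is a cone of the same kind and of smaller dimension. The derivative $\chi(y)$ of $\psi$ at $p$ in the direction $(0,y)$ is convex, Lipschitz and homogeneous. On $U_p$ we have $\psi(s,y)\ge s\psi(p)+\chi(y)$.

Let $\delta=\varepsilon(1-\cos\vartheta)/3$. By induction there is a convex homogeneous PL function $\tilde\chi$ with $\chi\le\tilde\chi\le\chi+\delta|\cdot|$. Set
$$\ell_p(s,y)=s(\psi(p)+\varepsilon+\delta)+\tilde\chi(y).$$
Then $\ell_p(p)>\psi_1(p)$. On the unit vectors of $U_p$ we have $\ell_p\le\psi+\varepsilon s+2\delta$. So $\ell_p\le\psi+3\varepsilon$ there, and $\ell_p<\psi_1$ at angle $\vartheta$.

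Cover the unit vectors by finitely many of the open sets $\{x\in U_p:\ell_p(x)>\psi_1(x)\}$. Let $\tilde\psi(x)$ be the maximum of the corresponding $\ell_p(x)$ with $x\in U_p$. Then $\tilde\psi>\psi_1$ away from the apex, so $\ell_p$ plays no role near the boundary of $U_p$. Away from the apex, $\tilde\psi$ is therefore locally a maximum of convex PL functions. Along a geodesic through the apex, with unit directions $\xi$ and $\xi'$, it is convex because $\tilde\psi(\xi)+\tilde\psi(\xi')\ge\psi(\xi)+\psi(\xi')\ge0$.
\end{proof}

\begin{prop}\label{prop:b}
There is a polyhedral function $b$ on $X$ such that:
\begin{enumerate}
\item $b''\ge b$ and $F\le b\le 2F$;
\item near $o$, the function $b$ is a multiple of $\cosh\dist(o,\cdot)$;
\item with $j(v)=\lfloor\log F(v)\rfloor$, the restrictions of $e^{-j(v)}b$ to the stars of the vertices $v$ fall into finitely many classes.
\end{enumerate}
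\end{prop}

\begin{proof}
A {\em bump} is a closed ball $B$ of radius at most $1$, together with a polyhedral function $\ell$ defined near $B$ such that $\ell''\ge\ell$. It is {\em adapted} to a positive function $E$ if $\ell<E$ on $\partial B$ and $\ell<2E$ on $B$.

Let $E$ be positive and Lipschitz near $p$, with $E''\ge2E$. We claim that there are arbitrarily small adapted bumps centred at $p$ with $\ell(p)>E(p)$. A small ball around $p$ is a hyperbolic cone. To the point at distance $r$ in the direction $\xi$, we give the coordinates $s=\cosh r$ and $y=(\sinh r)\,\xi$, where $y$ lies in the tangent cone. Near $p$ we have $E''-E\ge E(p)/2$. Integrating along rays gives
$$E(s,y)\ge E(p)s+d_pE(y)+\tfrac12E(p)(s-1).$$
The directional derivative $d_pE$ is convex on the tangent cone. Lemma \ref{lm:cone} gives a convex homogeneous PL function $\tilde\chi$ within $\delta|\cdot|$ of it. Put $\ell=(E(p)+\delta)s+\tilde\chi(y)$. Once a small radius is fixed, the required inequalities between $\ell$ and $E$ hold for small $\delta>0$.

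A geodesic near $p$ either lies on a geodesic through $p$, or spans with $p$ a hyperbolic sector of angle less than $\pi$. There $(s,y)$ are hyperboloid coordinates, so $(s,y)''=(s,y)$, and $\tilde\chi$ is a maximum of linear forms in $y$. Hence $\ell''\ge\ell$, and the claim is proved.

For each vertex $v$, restrict $e^{-j(v)}F$ to a subcomplex of bounded size containing the $2$-neighbourhood of the star of $v$. These subcomplexes have finitely many types. Since $\log F$ is $2$-Lipschitz, the restrictions form a relatively compact set of continuous functions on each type. Every function $E$ in its closure is positive and Lipschitz, and satisfies $E''\ge2E$ near the star. By the claim, the closed star is covered by the sets $\{x\in B:\ell(x)>E(x)\}$ of finitely many adapted bumps centred in it. The same bumps work for all functions uniformly close to $E$. By compactness, finitely many such families of bumps serve for all vertices. Multiplying by $e^{j(v)}$, we get bumps adapted to $F$.

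For the finitely many stars within distance $1$ of $o$ we choose the bumps separately. At $o$ we take $\ell=(1+\delta)\cosh\dist(o,\cdot)$, and we take the other balls so small that they miss $o$.

Let $b(x)$ be the maximum of $\ell(x)$ over the chosen bumps with $x\in B$. Then $F<b<2F$, and no bump plays a role near the boundary of its ball. So $b$ is locally a finite maximum of polyhedral functions with $\ell''\ge\ell$, and (1)--(3) follow.
\end{proof}

The level sets of $b$ are curved, so we correct them slightly. Let $a$ be the polyhedral function equal to $1$ at the vertices of an edgewise subdivision of $X$, and linear on its simplices. For a fine subdivision we have $\frac12\le a\le2$, and $\log a$ is $\frac14$-Lipschitz. We identify $X$ radially with $\{a=1\}\subset\hat X$, and from now on we use the piecewise affine structure of this hypersurface. In it, the function $u=b/a$ is PL. Put
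$$W_j=\{u\le\theta e^j\},\qquad N_j=\{u=\theta e^j\}\qquad(j\ge0).$$

Take a triangulation of finite type on whose simplices $a$ and $b$ are linear. The values of $\log u$ at its vertices form finitely many classes modulo $\Z$. We choose $\log\theta$ outside these classes, so that $W_j$ is a compact PL manifold with boundary $N_j$. We also take $\theta$ so large that, on $\{u\ge\theta/2\}$, the function $b$ exceeds its maximum on the ball $B(o,2)$.

Let $W_*$ be a small $n$-simplex with $o$ in its interior, inside a ball where (2) holds. Refine the triangulation to a triangulation $\T$ of finite type in which $W_*$ and all the $N_j$ are subcomplexes. It is a bounded complex, and its metric is bi-Lipschitz to that of $X$.

\subsection{The gradient flow}
Gradient flows exist in all complete CAT(0) spaces \cite{Ma}. We need an explicit description, which is related to the gradient matchings of \cite{AB}.

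Let $v_x$ be the minimum point of the strictly convex function $v\mapsto d_xb(v)+|v|^2/2$ on the tangent cone at $x$. By minimality and the convexity of $b$,
\begin{equation}\label{eq:grad}
d_xb(v_x)=-|v_x|^2,\qquad d_xb(w)\ge-\langle v_x,w\rangle\quad\text{for all }w.
\end{equation}
For $x\ne o$ it follows that $|v_x|=\sup_{y\neq x}(b(x)-b(y))/\dist(x,y)>0$. In particular $|v_x|$ is lower semicontinuous.

Let $x\in\inte\tau$ with $\tau\in\T$. The tangent cone is the product of $T_x\tau$ and the normal cone of $\tau$, and $d_xb$ splits accordingly. In each simplex containing $\tau$, the normal cone lies in the Minkowski orthogonal of the span of $\tau$. So the normal part $\psi_\tau$ of $d_xb$ does not depend on $x$. The minimum point of $\psi_\tau+|\cdot|^2/2$ lies in the relative interior of the normal cone to $\tau$ in a unique simplex $\tau^+\supset\tau$. Then
$$v_x=-\nabla(b|_{\tau^+})(x),$$
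and this vector points into the interior of $\tau^+$. At the minimum point, the derivative in the directions normal to $\tau^+$ is $\psi_{\tau^+}$. Hence $\psi_{\tau^+}\ge0$, and $(\tau^+)^+=\tau^+$.

For each simplex $\sigma$ write $b|_\sigma=-\langle\cdot,p_\sigma\rangle$, with $p_\sigma$ in the span of $\sigma$. With $\sigma=\tau^+$ we get
\begin{equation}\label{eq:v}
v_x=p_\sigma-b(x)x,\qquad|v_x|^2=b(x)^2+\langle p_\sigma,p_\sigma\rangle .
\end{equation}
The {\em flow line} $(x_t)$ of a point $x\ne o$ follows this vector field in $\sigma$ until it reaches $\partial\sigma$, and then starts again by the same rule. By (\ref{eq:v}), its lift
\begin{equation}\label{eq:lift}
\hat x_t=\exp\Big(\int_0^tb(x_r)\,dr\Big)\,x_t\ \in\hat X
\end{equation}
moves in the constant direction $p_\sigma$ while it is in the cone over $\sigma$. So a flow line is made of straight segments.

\begin{lm}\label{lm:flow}
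A flow line never returns to an open simplex that it has left. It has finitely many segments, is defined for all $t\ge0$, and tends to $o$. For two flow lines, the upper right derivative of their distance satisfies
\begin{equation}\label{eq:contract}
\frac{d^+}{dt}\dist(x_t,y_t)\le-\int_{[x_t,y_t]}b .
\end{equation}
\end{lm}

\begin{proof}
The quantity $\kappa=|v_x|^2-b(x)^2$ depends only on the open simplex containing $x$. It is constant along each segment, and by lower semicontinuity it does not increase at the break points. Suppose that a flow line passes through $x$ and later through $x'$, both in $\inte\tau$. Then $\kappa$ is constant in between, and this part of the line has length
$$\int_{b(x')}^{b(x)}\frac{d\beta}{\sqrt{\beta^2+\kappa}}.$$
Since $|\nabla(b|_\tau)|\le\sqrt{b^2+\kappa}$, the straight segment from $x$ to $x'$ in $\tau$ is at least as long. That segment is a local geodesic, hence the unique geodesic of $X$ between these points. So the flow line coincides with it.

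The set $\{b\le b(x)\}$ meets finitely many simplices, so there are finitely many segments. Near $o$ the flow is radial and does not reach $o$. Outside any neighbourhood of $o$ the speed is bounded below. So the line is defined for all times and tends to $o$.

Let $\xi$ and $\xi'$ be the inward unit directions of the geodesic $[x_t,y_t]$ at its ends. By the first variation formula and (\ref{eq:grad}), the left side of (\ref{eq:contract}) is at most
$$-\langle v_{x_t},\xi\rangle-\langle v_{y_t},\xi'\rangle\le d_{x_t}b(\xi)+d_{y_t}b(\xi').$$
The last sum is minus the integral of $b''$ along the geodesic, and $b''\ge b$.
\end{proof}

In particular, flow lines depend continuously on their initial points. By Proposition \ref{prop:b}(3), $\log b$ and $\log u$ are Lipschitz, and so $|v_x|\le C_3b(x)$. If $\dist(o,x)\ge2$, let $x'$ be the point of $[o,x]$ at distance $1$ from $x$. Then $b(x')\le2F(x')\le F(x)/2\le b(x)/2$, so that $|v_x|\ge b(x)/2$. Consequently, outside $B(o,2)$,
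\begin{equation}\label{eq:rate}
\log u\ \text{decreases by at least $1/4$ per unit length along flow lines.}
\end{equation}

\subsection{The retractions}
Fix an integer $T\ge1$. For $j\ge0$ put $\Omega=W_{j+T}\setminus\inte W_j$. The flow line of a point $x\in\Omega$ meets $N_j$ in exactly one point $\rho(x)$, after a length at most $4T$. By (\ref{eq:rate}), the hitting time and the retraction $\rho:\Omega\to N_j$ are continuous.

\begin{lm}\label{lm:lip}
There are $C,\gamma>0$, independent of $j$ and $T$, such that the restriction of $\rho$ to $N_{j+T}$ is $Ce^{-\gamma T}$-Lipschitz.
\end{lm}

\begin{proof}
Let $x\in N_{j+T}$ reach $N_j$ at time $t$. As $y\to x$, inequality (\ref{eq:contract}) gives
$$\dist(x_t,y_t)\le(1+o(1))\exp\Big(-\int_0^tb(x_r)\,dr\Big)\dist(x,y).$$
Along the flow, $(\log b)'=-|v|^2/b\ge-C_3^2b$. So the integral is at least $C_3^{-2}(T-\log4)$. Since $\log u$ is Lipschitz, (\ref{eq:rate}) shows that $\dist(y_t,\rho(y))\le C\dist(x_t,y_t)$. This bounds the pointwise Lipschitz constant of $\rho$ at every point of $N_{j+T}$, hence the factor by which it multiplies lengths.
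\end{proof}

\begin{lm}\label{lm:proj}
We have $\rho=S\circ\pi$, where $S:\Omega\to N_j$ is simplicial for some subdivisions, and $\pi$ is a homeomorphism of $\Omega$ which restricts to a projective automorphism of each simplex. Both are the identity on $N_j$. For fixed $T$, these data are of finite type as $j$ varies.
\end{lm}

\begin{proof}
Let $\hat\rho(x)$ be the lift (\ref{eq:lift}) at the hitting time, extended homogeneously to the cone over $\Omega$. This map is continuous. The {\em itinerary} of $x$ is the list of open simplices visited by its flow line, up to $N_j$. Each segment of the lift projects its initial point along some $p_\sigma$ to a face. So the points with a given itinerary form a relatively open convex polyhedral cone, on which $\hat\rho$ is linear.

By Lemma \ref{lm:flow} and the bound on lengths, itineraries have bounded length. The cones and the linear maps depend only on the directions of the vectors $p_\sigma$ in a bounded neighbourhood, and these are of finite type. Thus $\hat\rho$ is piecewise linear, and there are subdivisions of finite type for which it is a simplicial map of cone complexes.

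Write $\hat\rho(v)=c_vS(v)$ at each vertex $v$, with $c_v>0$ and $S(v)$ a vertex of $N_j$. Extend $S$ simplicially, and put $\pi(\sum x_vv)=\sum c_vx_vv/\sum c_vx_v$. These maps have the stated properties.
\end{proof}

\begin{lm}\label{lm:collapse}
Let $P\subset\Omega$ be a compact polyhedron which contains the flow line of each of its points down to $N_j$. Then $P$ collapses to $P\cap N_j$.
\end{lm}

\begin{proof}
Let $m(x)$ be the number of segments of the flow line from $x$ to $N_j$. If $m(x)\ge1$, let $\sigma(x)$ be the simplex whose interior contains the interior of the first segment. A limit of lines with $m$ segments is a union of at most $m$ straight pieces, each lying in a simplex. So it has at most $m$ segments. If it has exactly $m$, its first segment is the limit of the first segments.

Order the simplices of $\Omega$ by nondecreasing dimension, and the pairs $(m,\sigma)$ lexicographically. By the previous remark, the sublevel sets of $(m(x),\sigma(x))$ are closed. They filter $P$ by compact polyhedra, starting with $P\cap N_j$. Let $P^-\subset P^+$ be consecutive terms, so that $Z=P^+\setminus P^-$ corresponds to a single pair $(m,\sigma)$. It suffices to collapse $P^+$ to $P^-$.

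The vector $p_\sigma$ is not in the cone over $\sigma$, since some flow line leaves $\sigma$. Nor is $-p_\sigma$, since $b>0$. So the exit point in the direction $p_\sigma$ defines a continuous piecewise projective map $e:\sigma\to\partial\sigma$. If $x\in Z$, then $e(x)\in P^-$ and $[x,e(x))\subset Z$. By continuity of the flow, each nonempty fibre $Z\cap e^{-1}(y)$ is a segment which contains its top end and omits its bottom end $y$.

Subdivide $e(\sigma)$ into convex cells so that, over each open cell, $Z$ is empty or is the interior of a convex polytope together with its open top facet. Remove these pieces in order of decreasing dimension. Since $P^-$ is closed and $e$ is continuous, what remains is closed at each step. Each removal is thus the collapse of a convex polytope through a free facet.
\end{proof}

\begin{lm}\label{lm:balls}
Let $s$ be the restriction of $S$ to $N_{j+T}$. For each dual cell $D$ of the subdivision of $N_j$, the sets $S^{-1}(D)$ and $s^{-1}(D)$ are PL balls. In particular $s$ is transversely cellular.
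\end{lm}

\begin{proof}
The map $\pi$ carries any subdivision of its triangulation to an isomorphic subdivision. So it preserves the PL type of any finite system of subpolyhedra, and we may work with $P=\rho^{-1}(D)$ and $Q=P\cap N_{j+T}$.

Put $E=D\cup\rho^{-1}(\partial D)$. By Proposition \ref{prop:cohen}, $P$ is a PL manifold with boundary $E\cup Q$. Moreover, $Q$ is a submanifold of codimension zero in $\partial P$, possibly empty, with boundary $E\cap Q$. Hence $E$ is the closure of $\partial P\setminus Q$, and is a PL manifold too.

By Lemma \ref{lm:collapse}, $P$ and $E$ collapse to the ball $D$. A collapsible PL manifold is a ball, and the closure of the complement of a ball of codimension zero in a PL sphere is a ball \cite[Chapter 3]{RS}. So $P$, $E$ and $Q$ are balls.
\end{proof}

\begin{lm}\label{lm:product}
Let $h:N_{j+T}\to N_j$ be PL homeomorphisms of finite type following $s$. There are uniformly bi-Lipschitz homeomorphisms $\Omega\to N_j\times[0,1]$ which are the identity on the bottom and $h\circ\pi$ on the top.
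\end{lm}

\begin{proof}
Define $\Psi(x)=(x,0)$ on $N_j$ and $\Psi(x)=(h(x),1)$ on $N_{j+T}$. We extend $\Psi$ to the balls $S^{-1}(D)$ in order of increasing dimension. At each step, $\Psi$ is already a PL homeomorphism from the boundary $D\cup S^{-1}(\partial D)\cup s^{-1}(D)$ onto the boundary of $D\times[0,1]$, and we extend it by coning. The result is a PL homeomorphism of finite type, and we take $\Psi\circ\pi$.
\end{proof}

\subsection{Proof of Theorem \ref{TH1}}
Each flow line starting outside $W_*$ crosses $\partial W_*$ once, radially. So Lemmas \ref{lm:proj} to \ref{lm:product} apply without change to the region $W_0\setminus\inte W_*$ and its retraction onto $\partial W_*$. Hence $N_0$ is a PL sphere, and $W_0$ is bi-Lipschitz to a ball, and therefore to the cone over its boundary. By Lemma \ref{lm:balls}, all the $N_j$ are PL spheres of dimension $d=n-1$.

Let $\Lambda$ bound the number of simplices of $\T$ at a vertex. It does not depend on $T$. By Lemma \ref{lm:lip}, we can choose $T$ so that the maps $f_k:N_{(k+1)T}\to N_{kT}$ given by the flow are $\lambda(d,\Lambda)$-Lipschitz. By Lemmas \ref{lm:proj} and \ref{lm:balls}, they have factorizations $f_k=s_k\circ\pi_k$ as in Theorem \ref{TH2}.

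Let $h_k$ be the homeomorphisms given by that theorem. The maps of Lemma \ref{lm:product} glue to a homeomorphism from $X$ to the telescope of $(h_k\circ\pi_k)$. It changes lengths by a bounded factor on each piece, so it is bi-Lipschitz. By Theorem \ref{TH2}, this telescope is bi-Lipschitz to $\R^n$ with a complete smooth metric of pinched negative curvature.\qed

\subsection{Boundaries and groups}
We finally prove Corollary \ref{cor:groups}. Let $\Phi:X\to M$ be the bi-Lipschitz homeomorphism given by Theorem \ref{TH1}. As a quasi-isometry between proper geodesic hyperbolic spaces, it induces a bi-H\"older homeomorphism between their boundaries \cite[Chapter 7]{GH}. Since the curvature of $M$ is pinched, the map from a unit tangent sphere to the boundary of $M$ is bi-H\"older, by comparison with the two spaces of constant curvature (see \cite{AS}). This gives the first assertion. For the second, we conjugate the action by $\Phi$.\qed

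\end{document}
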